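\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage[linktocpage=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cP}{\mathcal P}
\newcommand{\sA}{\mathsf A}
\newcommand{\sM}{\mathsf M}
\newcommand{\bu}{\mathbf u}
\newcommand{\be}{\mathbf e}
\newcommand{\he}{h_{\mathrm{ell}}}
\newcommand{\hw}{h_{\mathrm{hyp}}}
\newcommand{\pa}{\partial}
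\DeclareMathOperator{\Ein}{Ein}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Shock fronts of the Einstein--Euler equations]{Shock fronts of the 3D Einstein--Euler equations without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Cauchy problem for the Einstein--Euler equations when the fluid has a uniformly stable shock along a closed surface of arbitrary shape. A displacement of the shock creates a surface layer in the linearized Einstein equations. We absorb this layer by a space-time elliptic decomposition, introduced by H.~Zhang for rough solutions of the relativistic Euler equations, and we couple the result to the Kreiss--Majda estimate. In this way we prove that piecewise smooth compatible data have a development with a shock front, unique up to isometry near the initial slice. Its metric has the optimal regularity $C^{1,1}$. No symmetry, analyticity or smallness is assumed.

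We also show that the compatibility conditions and the constraint equations can be met together. Any constrained data with such a shock become compatible after a small change in an arbitrarily thin layer, which keeps the constraints and the states at the shock.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns shock waves in a self-gravitating relativistic fluid. The unknowns are a Lorentz metric $g$ of signature $(-,+,+,+)$, the energy density $\varrho$, the number density $n>0$, and a future unit vector field $u$. They satisfy the Einstein--Euler equations\footnote{Greek indices run from $0$ to $3$, the indices $i,j$ of tensors run from $1$ to $3$, and repeated indices are summed.}
\begin{equation}\label{EE}
\Ein(g)=\cT,\qquad \nabla_\mu(nu^\mu)=0,\qquad \cT^{\mu\nu}=(\varrho+p)u^\mu u^\nu+pg^{\mu\nu}.
\end{equation}
The pressure $p(\varrho,n)$ is a smooth function on a convex open set $\mathcal O$, on which
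\begin{equation}\label{eos}
\varrho+p>0,\qquad 0<c^2:=\pa_\varrho p+\frac{n\,\pa_np}{\varrho+p}<1 .
\end{equation}
Barotropic laws $p=p(\varrho)$ are included.

In coordinates $(t,x)$ with spacelike slices we write
\[
U=(\varrho,n,u_1,u_2,u_3)\in\mathcal O\times\R^3,\qquad F^\mu(g,U)=(\cT^{\mu\nu},nu^\mu)\in\R^5,\qquad A^\mu=\pa_UF^\mu .
\]
The conservation laws $\nabla_\mu\cT^{\mu\nu}=0$ and $\nabla_\mu(nu^\mu)=0$ then take the form
\begin{equation}\label{fluid}
A^\mu(g,U)\pa_\mu U=\mathcal B(g,U)\,\pa g .
\end{equation}
It is classical \cite{CB} that this system is symmetrizable hyperbolic in every timelike direction, and that $\det(A^\mu\xi_\mu)$ is a nonzero multiple of
\begin{equation}\label{char}
(u^\mu\xi_\mu)^3\Big((u^\mu\xi_\mu)^2-c^2(g^{\mu\nu}+u^\mu u^\nu)\xi_\mu\xi_\nu\Big).
\end{equation}
In particular its characteristics have constant multiplicity.

\subsection{Definitions}
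A function is \emph{piecewise smooth} with respect to a hypersurface if it is smooth up to that hypersurface from each side. We write $f_\pm$ for the two pieces or their traces, and $[f]=f_+-f_-$. Across a discontinuity with conormal $\nu$, the fluid has to satisfy the Rankine--Hugoniot conditions
\begin{equation}\label{RH}
[F^\mu]\nu_\mu=0 .
\end{equation}

Suppose that \eqref{RH} holds at a point, with $\nu$ a unit spacelike covector and $\nu(u_\pm)>0$. Thus the fluid flows from the side $-$ to the side $+$. By \eqref{RH}, the projections of $u_\pm$ to $\ker\nu$ are parallel. Hence there is an orthonormal frame, with $e_1$ dual to $\nu$, in which
\begin{equation}\label{frame}
u_\pm=\cosh a_\pm\,e_0+\sinh a_\pm\,e_1 .
\end{equation}
We set $v_\pm=\tanh a_\pm$. The Lax inequalities are
\begin{equation}\label{Lax}
v_->c_-,\qquad 0<v_+<c_+ .
\end{equation}
They make $A^\mu\nu_\mu$ invertible on both sides. So, for fixed $(\varrho_-,n_-)$, the conditions \eqref{RH} determine $a_+$ and $p_+$ locally as functions of $a_-$.

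\begin{definition}\label{d:stable}
We call $(U_-,U_+,\nu)$ a \emph{uniformly stable shock} if \eqref{RH} and \eqref{Lax} hold and
\begin{equation}\label{stab}
v_+<v_-,\qquad \frac{dp_+}{da_-}>0,\qquad \frac{da_+}{da_-}<\frac{c_+^2-v_+v_-}{c_+^2-v_+^2}.
\end{equation}
\end{definition}

\begin{remark}
Criteria of this kind go back to Kontorovich \cite{Ko}; see also Anile--Russo \cite{AR}. For $p=c^2\varrho$ with constant $c$, the conditions \eqref{RH} give $v_+v_-=c^2$ and $\varrho_+/\varrho_-=\sinh 2a_-/\sinh 2a_+$. So for this law every Lax shock, of any strength, satisfies \eqref{stab}.
\end{remark}

Let $\Sigma$ be an oriented $3$-manifold and $S\subset\Sigma$ a compact, connected, oriented surface without boundary.

\begin{definition}\label{d:data}
\emph{Shock data} on $(\Sigma,S)$ consist of a Riemannian metric $\bar g\in C^1$, a symmetric tensor $K\in C^0$ and a fluid state $U_0$, all piecewise smooth, with the following two properties. Here $\mathbf N$ stands for the future unit normal of $\Sigma$.
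\begin{enumerate}
\item The constraint equations hold on $\Sigma\setminus S$:
\begin{equation}\label{con}
\Phi(\bar g,K):=\Big(\tfrac12\big(R(\bar g)+(\tr K)^2-|K|^2\big),\ \dive K-d\tr K\Big)
=\big(\cT(\mathbf N,\mathbf N),\ \cT(\mathbf N,\cdot)|_{T\Sigma}\big).
\end{equation}
\item There is a smooth covector field $\nu$ along $S$, annihilating $TS$, such that $(U_{0-},U_{0+},\nu)$ is a uniformly stable shock at every point. It is oriented towards the side $+$.
\end{enumerate}
\end{definition}

\begin{definition}\label{d:dev}
A \emph{development} of shock data is a triple $(g,U,\cS)$ on a neighborhood of $\{0\}\times\Sigma$ in $[0,\infty)\times\Sigma$ such that:
\begin{enumerate}
\item $\cS$ is a smooth timelike hypersurface which meets $\{t=0\}$ in $S$, with conormal $\nu$ there;
\item $g\in C^1$ and $U$ are piecewise smooth with respect to $\cS$ and induce the data;
\item \eqref{EE} holds off $\cS$, and \eqref{RH} holds on $\cS$.
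\end{enumerate}
A \emph{formal development} is a triple defined near $\{0\}\times S$ which satisfies (1) and (2), and satisfies (3) to infinite order at $\{0\}\times S$. The data are \emph{compatible} if they have a formal development.
\end{definition}

A development solves \eqref{EE} and the conservation laws in the sense of distributions. Compatibility is obviously necessary for its existence, and it involves only the Taylor series of the data along $S$. It is the invariant form of the corner conditions in Majda's theory.

\subsection{History and motivation}
For smooth data, Four\`es-Bruhat \cite{FB} proved local existence for \eqref{EE}; see \cite{CB} for this and for uniqueness up to isometry. On a fixed flat background the local theory also covers shocks. Building on Kreiss \cite{Kr}, Majda \cite{M1,M2} proved that uniformly stable multidimensional shock fronts persist for a short time. M\'etivier \cite{Me} later sharpened this theorem. For relativistic fluids in Minkowski space, Christodoulou \cite{C1,C2} studied the formation of shocks and a restricted form of their development.

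When the fluid gravitates, the existence theorems for shocks that we know of assume a symmetry which leaves one space variable. Cahill--Taub \cite{CT} and Smoller--Temple \cite{ST} constructed special spherical solutions. Groah--Temple \cite{GT} and Burtscher--LeFloch \cite{BL} solved the spherically symmetric problem in the class of bounded variation. Barnes--LeFloch--Schmidt--Stewart \cite{BLSS} and LeFloch--Rendall \cite{LR} treated Gowdy symmetry. Israel \cite{Is} and Reintjes--Temple \cite{RT} studied the regularity of the metric for shock solutions which are assumed to exist. To our knowledge, the analogue of Majda's theorem in general relativity has remained open. We refer to Disconzi \cite{Dis} for a survey of the area.

The closest results without symmetry concern interfaces which move with the matter. Andersson--Oliynyk \cite{AO} solved a transmission problem for quasilinear wave equations, and Andersson--Oliynyk--Schmidt \cite{AOS} applied it to elastic bodies. Miao--Shahshahani \cite{MS} treated the hard phase liquid. These works also need compatibility conditions, and \cite{AOS} points out the difficulty of describing the data which satisfy them together with the constraints. A shock differs from these interfaces in two ways. The fluid crosses it, so comoving coordinates do not fix its position, and its stability rests on a spectral condition.

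Our starting point is an idea of Zhang \cite{Z}. In the relativistic Euler equations on Minkowski space, the wave equation for the velocity has a source which is too rough for the energy estimate, but which behaves well under differentiation along $u$. Zhang removes it by inverting the space-time elliptic operator with principal coefficients $m^{\alpha\beta}+2u^\alpha u^\beta$. The only second derivatives of the elliptic part which remain are taken along $u$. We apply this decomposition to the metric, with $u$ replaced by a unit timelike field tangent to the shock.

\subsection{Statement of result}
Our first theorem extends Majda's existence theorem to the Einstein--Euler equations.

\begin{theorem}\label{t1}
Assume \eqref{eos}, and let $(\bar g,K,U_0)$ be compatible shock data.
\begin{enumerate}
\item The data have a development. Its metric is locally $C^{1,1}$, and it can be chosen to agree with any given formal development to infinite order at $\{0\}\times S$.
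\item Any two developments are isometric near $\{0\}\times\Sigma$. The isometry is $C^2$ and piecewise smooth, it is the identity on $\Sigma$, and it preserves the fluid variables and the shock.
\item If a family of formal developments depends smoothly on a parameter near $0\in\R^d$, then for small parameters the developments can be chosen on a common neighborhood of $\{0\}\times S$, with the front and the two sides depending smoothly on the parameter.
\end{enumerate}
\end{theorem}

\begin{remark}
Since $\cT$ jumps across $\cS$, the metric is not $C^2$ in any coordinates.
\end{remark}

Our second theorem shows that compatible data are plentiful.

\begin{theorem}\label{t2}
Assume \eqref{eos}.
\begin{enumerate}
\item Prescribe along $S$ the first order jet of $\bar g$, the value of $K$, and a smooth family of uniformly stable shocks with conormals as in Definition \ref{d:data}. Then there are shock data on a neighborhood of $S$ with these values.
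\item Let $(\bar g,K,U_0)$ be any shock data on $(\Sigma,S)$. For every small $\varepsilon>0$ there are compatible shock data $(\bar g_\varepsilon,K_\varepsilon,U_\varepsilon)$ which have the same traces on $S$, coincide with the given data outside the $\varepsilon$-neighborhood of $S$, and satisfy
\[
\|\bar g_\varepsilon-\bar g\|_{C^1}+\|K_\varepsilon-K\|_{C^0}+\|U_\varepsilon-U_0\|_{L^\infty}\le C\varepsilon .
\]
\end{enumerate}
\end{theorem}

\begin{remark}
Together, the two theorems show that gravity places no restriction on the initial shape, the upstream state or the strength of a uniformly stable shock. The results are local in time and belong to the piecewise smooth category. We do not treat weakly stable shocks, or the birth of a shock from a smooth flow.
\end{remark}

\subsection{Strategy of the proof}\

\textit{$\bullet$ Step 1: The surface layer.} We flatten the front and linearize in Alinhac's good unknowns \cite{Al}. Let $h$, $V$ and $\psi$ be the variations of the metric, the fluid and the front. The second derivatives of $g$ jump at the shock, so moving the front gives, schematically,
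\[
\Box_gh=\psi\,\delta_{\cS}+V+\cdots,\qquad A^\mu\pa_\mu V=\pa h+\cdots .
\]
The second equation needs $h\in H^1$. The layer lies only in $H^{-\frac12-}$, so the usual Sobolev estimates for the first equation give only $h\in H^{\frac12-}$.

\textit{$\bullet$ Step 2: Elliptic decomposition.} Let $Y$ be a unit timelike field tangent to the front. We write $h=\he+\hw$, where $\he$ solves an elliptic equation with principal coefficients $g^{-1}+2Y\otimes Y$ and carries the layer. The source of $\hw$ is then essentially $Y^2\he$. It is in $L^2$ as soon as $\psi\in H^1$, and this is the regularity supplied by the Kreiss--Majda estimate.

\textit{$\bullet$ Step 3: The nonlinear problem.} Tame estimates and the Nash--Moser theorem solve the reduced equations. We use a gauge source which moves with the front, so that the coordinates need no compatibility conditions of their own. The Rankine--Hugoniot conditions carry the gauge condition across the shock.

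\textit{$\bullet$ Step 4: Uniqueness and data.} An ordinary differential inequality along the front shows that two developments have the same Taylor series, and we then put them in a common gauge. For Theorem \ref{t2}, we solve the equations formally from a prescribed front and read the constraints as the definition of the fluid state.

\subsection{Organization of the paper}
Section \ref{s2} collects the known results that we use. Section \ref{s3} proves the linear estimates. Section \ref{s4} reduces the existence statement to Proposition \ref{p:red}, which is proved in Section \ref{s5}. Uniqueness is proved in Section \ref{s6}, and Theorem \ref{t2} in Section \ref{s7}. The appendix checks that \eqref{stab} implies Majda's condition.

\section{Preliminaries}\label{s2}

\subsection{Notations and norms}
A collar of $S$ in $\Sigma$ is diffeomorphic to a collar of a copy of $S$ embedded in a ball of $\T^3$. We fix such an identification. Let $w$ be the Euclidean signed distance to $S$, positive on the side $+$, and let $z$ be the nearest point of $S$. Set
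\[
M_T=[0,T]\times\T^3,\qquad S_T=[0,T]\times S .
\]
Functions on $M_T$ are piecewise smooth with respect to $S_T$, and their $C^m$ norms are taken piecewise. A function is \emph{flat} if it vanishes to infinite order at $t=0$. We extend flat functions by zero to $t<0$.

For $\gamma\ge1$ we put
\[
\|f\|_m^2=\sum_{|\beta|\le m}\int_{M_T\setminus S_T}e^{-2\gamma t}|\pa^\beta f|^2,
\]
where $\pa$ includes $\pa_t$. The corresponding norm on $S_T$ is $|f|_m$. For flat $f$, integration by parts in $t$ and the trace inequality give
\begin{equation}\label{poin}
\gamma\|f\|_m\le\|f\|_{m+1},\qquad \gamma|f|_m\le|f|_{m+1},\qquad |f_\pm|_m\lesssim\gamma^{-1/2}\|f\|_{m+1}.
\end{equation}
The constants implicit in $\lesssim$ never depend on $\gamma$.

\subsection{The Kreiss--Majda estimate}
Let $\sA^\alpha\pa_\alpha$ be a $5\times5$ system on $M_T$ with piecewise smooth coefficients, which is symmetrizable hyperbolic in the direction $dt$ and has constant multiplicities. Assume that $\sA^w=\sA^\alpha\pa_\alpha w$ is invertible on both sides of $S_T$. Let $\mathsf b^a\pa_a$ be a smooth $\R^5$-valued vector field on $S_T$; the index $a$ refers to the coordinates $(t,z)$. Consider
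\begin{equation}\label{KM}
\sA^\alpha\pa_\alpha V=f\quad\text{off }S_T,\qquad [\sA^wV]-\mathsf b^a\pa_a\psi=j\quad\text{on }S_T .
\end{equation}

Freeze the coefficients at a point of $S_T$. For $\zeta=\gamma\,dt+i\xi$, with $\gamma>0$ and $\xi$ a real covector on $S_T$, let $E(\zeta)$ be the space of traces $(V_+,V_-)$ of the solutions $e^{\zeta\cdot(t,z)}V(w)$ of the homogeneous system in $w\neq0$ which decay as $|w|\to\infty$. \emph{Majda's condition} requires that $\dim E(\zeta)=4$ and
\begin{equation}\label{Lop}
|V_+|+|V_-|+|\zeta||\psi|\le C\big|[\sA^wV]-\psi\,\mathsf b^a\zeta_a\big|
\end{equation}
for all such $\zeta$, all $(V_+,V_-)\in E(\zeta)$ and all $\psi\in\mathbb C$.

\begin{theorem}[Majda \cite{M1,M2}; see \cite{Me} and {\cite[Chapter 12]{BS}}]\label{tKM}
Assume Majda's condition on $S_T$. For flat $f$ and $j$, the problem \eqref{KM} has a unique flat piecewise smooth solution $(V,\psi)$, and for $\gamma\ge\gamma_0$,
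\begin{equation}\label{KMe}
\gamma^{1/2}\|V\|_0+|V_\pm|_0+|\psi|_1\le C\big(\gamma^{-1/2}\|f\|_0+|j|_0\big).
\end{equation}
The same estimate holds on every shorter time interval. If the coefficients are smooth functions of finitely many fields and stay in the class above, then Majda's condition is open, and $C,\gamma_0$ are uniform when the fields vary in a small $C^k$ neighborhood, for some fixed $k$.
\end{theorem}

This is often stated for a half space and $t\in\R$. The form above follows by causality and a partition of unity, because the commutators with cutoffs are absorbed for large $\gamma$. The next lemma is proved in the appendix.

\begin{lemma}\label{l:Lop}
At a uniformly stable shock with conormal $dw$, the coefficients $\sA^\alpha=A^\alpha$ and $\mathsf b^a=[F^a]$ satisfy Majda's condition, for every spacelike foliation. In particular, the three vectors $[F^a]$ are linearly independent.
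\end{lemma}

\subsection{The Nash--Moser theorem}
\begin{theorem}[Hamilton {\cite[Theorems II.3.1.1 and III.1.1.1]{H1}}]\label{tNM}
Let $P$ be a smooth tame map from an open subset of a tame Fr\'echet space to a tame Fr\'echet space. Suppose that $DP(\bu)$ is bijective for every $\bu$, and that $(\bu,\mathbf f)\mapsto DP(\bu)^{-1}\mathbf f$ is continuous and satisfies tame estimates. Then $P$ is a local diffeomorphism.
\end{theorem}

We apply it to flat piecewise smooth functions on $M_T$ and flat smooth functions on $S_T$, graded by the $C^m$ norms. By Seeley's extension operator, these spaces are tame direct summands of spaces of smooth functions on closed manifolds, so they are tame. The subspace $[f]=[\pa_wf]=0$ is again a tame direct summand: subtract a cutoff of $\mathbf 1_{w>0}([f]+w[\pa_wf])$.

\subsection{The reduced Einstein equations}
Let $\Gamma^\mu=g^{\alpha\beta}\Gamma^\mu_{\alpha\beta}=-\Box_gx^\mu$. Given a gauge source $H$, put $W=\Gamma-H$. The reduced equations are
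\begin{equation}\label{red}
\Ein(g)-\cT=\tfrac12\big(\mathcal L_Wg-(\dive W)g\big).
\end{equation}
As is well known \cite{CB}, they are equivalent to a system
\begin{equation}\label{red2}
g^{\alpha\beta}\pa_\alpha\pa_\beta g=\mathcal R(g,\pa g,U,H,\pa H)
\end{equation}
with $\mathcal R$ smooth.

\begin{lemma}\label{l:gauge}\
\begin{enumerate}
\item Smooth solutions of \eqref{fluid} and \eqref{red} satisfy $\Box_gW+\Ric\cdot W=0$.
\item Suppose that $g\in C^1$, $H\in C^0$ and $U$ are piecewise smooth with respect to a timelike hypersurface, and that \eqref{RH} and both traces of \eqref{red} hold on it. Then $[\nabla W]=0$.
\item If \eqref{red}, $W=0$ and the constraints hold on an open part of a spacelike slice, then $\nabla W=0$ there.
\end{enumerate}
\end{lemma}

\begin{proof}
The divergence of \eqref{red} gives (1). Next, if $\nabla W$ or its jump equals $\theta\otimes q$, then the right side of \eqref{red}, or its jump, contracted with $\theta$ equals $\frac12g^{-1}(\theta,\theta)q$.

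In (2) the field $W$ is continuous, so $[\nabla W]=\nu\otimes q$. By the Gauss--Codazzi equations, $\Ein^{\mu\beta}\nu_\beta$ contains no second transversal derivative of $g$, so it is continuous. By \eqref{RH}, so is $\cT^{\mu\beta}\nu_\beta$. Hence $q=0$. The proof of (3) is the same, with $\theta=dt$.
\end{proof}

\section{Energy estimates}\label{s3}

\subsection{The wave equation with a surface layer}
Let $G$ be a continuous piecewise smooth Lorentz metric on $M_T$ such that
\begin{equation}\label{G}
G_{00}<0,\qquad (G_{ij})>0 .
\end{equation}
Then $\pa_t$ is timelike and tangent to $S_T$. It follows that $(G^{ij})>0$, and in particular that $G^{ww}=G^{-1}(dw,dw)>0$.

\begin{lemma}\label{l:wave}
For flat $e$ and $k$, the problem
\begin{equation}\label{trans}
G^{\alpha\beta}\pa_\alpha\pa_\beta h=e\quad\text{off }S_T,\qquad [h]=0,\qquad [\pa_wh]=k
\end{equation}
has a unique flat piecewise smooth solution. For $\gamma\ge\gamma_0$ it satisfies
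\begin{equation}\label{wave}
\gamma^{1/2}\|h\|_1\le C\big(\gamma^{-1/2}\|e\|_0+\gamma^{-1}|k|_1\big).
\end{equation}
The constants depend only on the Lipschitz norm of $G$ and the lower bounds in \eqref{G}.
\end{lemma}

\begin{proof}
\textit{Step 1: Existence.} We use time derivatives and elliptic regularity, as in \cite{AO}. After subtracting a cutoff of $k\max(w,0)$, we may assume $k=0$. Mollify $G^{-1}$ and $e$ in the space variables and solve the resulting smooth Cauchy problem with zero data. Uniformly in the mollification, every $\pa_t^lG^{-1}$ is bounded in the Lipschitz norm and every $\pa_t^le$ in $L^\infty$.

Put $E_l(t)=\sum_{l'\le l}\|(\pa_t^{l'}h,\pa\pa_t^{l'}h)(t)\|_{L^2}$. The elliptic $H^2$ estimate for $G^{ij}\pa_i\pa_j$ gives, by induction on $l$,
\[
\|\pa^2\pa_t^{l-1}h(t)\|_{L^2}\le C_l\big(1+E_l(t)\big).
\]
This bounds the commutator of $\pa_t^l$ with the equation. So the energy inequality bounds each $E_l$ uniformly. In the limit we obtain a flat solution with $\pa_t^lh\in L^\infty_tH^2(\T^3)$ for all $l$.

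For the operator $G^{ij}\pa_i\pa_j$, an $H^2$ solution with piecewise $H^m$ source is piecewise $H^{m+2}$. This is the usual regularity theorem for transmission problems. By induction on $m$, and on $l$ for fixed $m$, all $\pa_t^lh$ are piecewise $H^{m+2}$. Hence $h$ is piecewise smooth, with $[h]=[\pa_wh]=0$.

\textit{Step 2: Decomposition.} Now let $k$ be general, and write $\Box=\pa_\alpha G^{\alpha\beta}\pa_\beta$. In the sense of distributions, \eqref{trans} says that
\[
\Box h=e_1+k_1\delta,\qquad e_1=e+(\pa_\alpha G^{\alpha\beta})\pa_\beta h,\qquad k_1=G^{ww}k,
\]
where $\delta$ is the surface measure on $\R\times S$. Extend $G$ to be independent of $t$ for $t\le0$ and for $t\ge T$. Extend $e^{-\gamma t}k_1$ evenly across $t=T$; this changes $|k_1|_1$ by a bounded factor. In Steps 2 and 3 the norms are taken over $t\in\R$, and \eqref{poin} holds for all functions of finite norm.

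Following \cite{Z}, we set $Y=(-G_{00})^{-1/2}\pa_t$ and
\[
\mathbf P=\Lambda\gamma^2-\pa_\alpha\mathsf P^{\alpha\beta}\pa_\beta,\qquad \mathsf P^{\alpha\beta}=G^{\alpha\beta}+2Y^\alpha Y^\beta .
\]
In a $G$-orthonormal frame containing $Y$, the matrix $\mathsf P$ is the identity. So $\mathbf P$ is elliptic in space-time. With $b=-2/G_{00}$ we have
\[
\Box=-\mathbf P+\Lambda\gamma^2-\pa_t\,b\,\pa_t .
\]
Define $\he$ by $\mathbf P\he=-k_1\delta$, and put $\hw=h-\he$ for $t<T$. The layer cancels, and
\begin{equation}\label{hw}
\Box\hw=e_1-\Lambda\gamma^2\he+\pa_t(b\,\pa_t\he).
\end{equation}

\textit{Step 3: The elliptic part.} We have
\[
\langle\mathbf Pf,e^{-2\gamma t}f\rangle=\int e^{-2\gamma t}\big(\Lambda\gamma^2f^2+\mathsf P^{\alpha\beta}\pa_\alpha f\pa_\beta f-2\gamma f\,\mathsf P^{0\beta}\pa_\beta f\big)\gtrsim\|f\|_1^2
\]
if $\Lambda$ is a large constant independent of $\gamma$. By the Lax--Milgram lemma and \eqref{poin}, $\he$ exists in the weighted space $H^1(\R\times\T^3)$, and $\|\he\|_1\lesssim\gamma^{-1/2}|k_1|_0$.

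Since $\pa_t\delta=0$, differentiation in $t$ gives
\[
\mathbf P\pa_t\he=-(\pa_tk_1)\delta+\pa_\alpha\big(\pa_t\mathsf P^{\alpha\beta}\,\pa_\beta\he\big).
\]
The same estimate, applied first to difference quotients, therefore yields
\begin{equation}\label{he}
\gamma\|\he\|_1+\|\pa_t\he\|_1\lesssim\gamma^{-1/2}|k_1|_1\lesssim\gamma^{-1/2}|k|_1 .
\end{equation}

\textit{Step 4: The hyperbolic part.} By \eqref{he}, the right side of \eqref{hw} is square integrable with the weight $e^{-2\gamma t}$. The energy inequality for wave equations with Lipschitz coefficients, on $-\infty<t<T$, gives
\[
\gamma\|\hw\|_1\lesssim\|e\|_0+\|h\|_1+\gamma^{-1/2}|k|_1 .
\]
Add \eqref{he} and absorb $\|h\|_1$ for large $\gamma$. This proves \eqref{wave}, and hence uniqueness.
\end{proof}

\subsection{The coupled linear system}
We write $\ell(\cdots)$ for a linear combination of the listed quantities with piecewise smooth coefficients. In the interior equations, $\psi$ is extended to the collar independently of $w$, and its coefficients are supported in the collar. Consider
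\begin{equation}\label{lin}
\begin{cases}
G^{\alpha\beta}\pa_\alpha\pa_\beta h=e+\ell(h,\pa h,V,\psi,\pa\psi)&\text{off }S_T,\\
\sA^\alpha\pa_\alpha V=f+\ell(h,\pa h,V,\psi)&\text{off }S_T,\\
[\sA^wV]-\mathsf b^a\pa_a\psi=j+\ell(h,\psi)&\text{on }S_T,\\
[h]=0,\qquad [\pa_wh]=\ell(\psi)&\text{on }S_T.
\end{cases}
\end{equation}
Let $\sM_i$ be $1$ plus the $C^i$ norm of all the coefficients.

\begin{proposition}\label{p:lin}
Assume the hypotheses of Theorem \ref{tKM} and Lemma \ref{l:wave}. For flat $\mathbf f=(e,f,j)$, the system \eqref{lin} has a unique flat piecewise smooth solution, and
\begin{equation}\label{tame}
\|(h,V,\psi)\|_{C^m}\le C_m\big(\|\mathbf f\|_{C^{m+3}}+\sM_{m+4}\|\mathbf f\|_{C^0}\big).
\end{equation}
Here $C_m$ depends only on $m$, $T$, $\sM_1$, a bound for $(\sA^w)^{-1}$ near $S_T$, and the constants in \eqref{G} and \eqref{KMe}. For fixed coefficients, the estimate holds on $M_\tau$ uniformly in $\tau\le T$. The same statements hold for the equations for $h$ alone, with $V$ and $\psi$ deleted.
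\end{proposition}

\begin{proof}
Set
\begin{align*}
\cN_m&=\gamma^{1/2}\big(\|h\|_{m+1}+\|V\|_m\big)+|V_\pm|_m+|\psi|_{m+1},\\
\cD_m(e,f,j,k)&=\gamma^{-1/2}\big(\|e\|_m+\|f\|_m\big)+|j|_m+\gamma^{-1}|k|_{m+1},\\
\mathcal K_m&=\textstyle\sum_{i=0}^m\sM_{i+1}\cN_{m-i}.
\end{align*}
By \eqref{poin}, $\gamma\cN_{m-1}\le\cN_m$.

\textit{Step 1: The uncoupled problem.} We claim that flat solutions of \eqref{KM} and \eqref{trans} satisfy
\begin{equation}\label{unc}
\cN_m\le C_m\big(\cD_m+\gamma^{-1}\mathcal K_m\big).
\end{equation}
For $m=0$ this follows from \eqref{KMe} and \eqref{wave}.

For $m\ge1$, take a finite family of smooth vector fields $Z$ made of three kinds: the field $\pa_t$; fields which near $S$ are independent of $w$ and span $TS$; and fields which vanish near $S$ and span all directions outside a thin collar. Let $Z^I$ be a product of at most $m$ of them. Then $[Z^Ih]=0$ and $[\pa_wZ^Ih]=Z^Ik$.

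By Leibniz' rule, the commutators of $Z^I$ with the two interior operators are bounded in $\|\cdot\|_0$ by
\[
C_m\sum_{i=0}^m\sM_{i+1}\big(\|h\|_{m+1-i}+\|V\|_{m-i}\big)\le C_m\gamma^{-1/2}\mathcal K_m .
\]
The commutator with the boundary operator in \eqref{KM} is bounded in $|\cdot|_0$ by
\[
C_m\sum_{i=1}^m\sM_i\cN_{m-i}\le C_m\gamma^{-1}\mathcal K_m .
\]
So the case $m=0$ bounds $\cN_0(Z^Ih,Z^IV,Z^I\psi)$ by the right side of \eqref{unc}.

It remains to estimate the normal derivatives in the thin collar, where $\sA^w$ and $G^{ww}$ are invertible. Differentiate the interior equations at most $m-1$ times. This expresses a derivative of $V$ containing $\pa_w$, or a derivative of $h$ containing $\pa_w^2$, through derivatives of the same order with fewer factors $\pa_w$. The errors contribute to $\cN_m$ at most
\[
C_m\gamma^{1/2}\big(\|e\|_{m-1}+\|f\|_{m-1}\big)+C_m\sum_{i=1}^m\sM_i\cN_{m-i}\le C_m\big(\cD_m+\gamma^{-1}\mathcal K_m\big).
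\]
Induction on the number of factors $\pa_w$ proves \eqref{unc}.

\textit{Step 2: The coupling.} Let $\boldsymbol\ell$ denote the four terms $\ell$ in \eqref{lin}. By \eqref{poin},
\[
\gamma^{-1/2}\big(\|h\|_{l+1}+\|V\|_l+|\psi|_{l+1}\big)+|h|_l+|\psi|_l+\gamma^{-1}|\psi|_{l+1}\lesssim\gamma^{-1/2}\cN_l .
\]
Hence Leibniz' rule gives
\begin{equation}\label{coup}
\cD_m(\boldsymbol\ell)\le C_m\gamma^{-1/2}\mathcal K_m .
\end{equation}

Solve \eqref{lin} by iteration, evaluating $\boldsymbol\ell$ on the previous iterate. The iterates are flat and piecewise smooth, and they do not depend on $m$ or $\gamma$. For fixed coefficients and fixed $m$, the bounds \eqref{unc} and \eqref{coup} show that the iteration is a contraction for $\cN_m$ when $\gamma$ is large. So it converges in every Sobolev norm. The contraction also gives uniqueness.

\textit{Step 3: The tame estimate.} Fix $\gamma$, depending on $m$ and the quantities in the statement, so that the terms with $i=0$ in \eqref{unc} and \eqref{coup} are absorbed at all orders up to $m$. Then
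\[
\cN_l\le C_m\Big(\|\mathbf f\|_{C^l}+\sum_{i=1}^l\sM_{i+1}\cN_{l-i}\Big),\qquad l\le m .
\]
Interpolation gives $\sM_{i+1}\sM_{l+1}\lesssim\sM_1\sM_{i+l+1}$. By induction and one more interpolation,
\[
\cN_m\le C_m\sum_{i=0}^m\sM_{i+1}\|\mathbf f\|_{C^{m-i}}\le C_m\big(\|\mathbf f\|_{C^m}+\sM_{m+1}\|\mathbf f\|_{C^0}\big).
\]
Sobolev embedding now gives \eqref{tame}. On $M_\tau$ we regard flat functions as functions on $(-\infty,\tau]\times\T^3$, so that the embedding and interpolation constants do not depend on $\tau$.
\end{proof}

\section{Proof of Theorem \ref{t1}: existence}\label{s4}

Away from $S$ the classical existence and uniqueness theorems apply \cite{FB,CB}. By the usual patching of local developments, it suffices to prove Theorem \ref{t1} near $\{0\}\times S$.

\subsection{Reduction to a fixed front}
We look for the front as a graph $w=\varphi(t,z)$. Let $\be=\chi(w)\nabla w$, where $\chi$ is supported in the collar and equals $1$ near $0$. For $\varphi$ small in $C^1$, the map
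\[
X(t,y)=\big(t,\ y+\varphi(t,z(y))\,\be(y)\big)
\]
is a smooth diffeomorphism of $M_T$ which sends $S_T$ to the front.

We compose the Cartesian components of $g$ and $U$ with $X$ and keep the same letters. The Cartesian derivatives become the commuting vector fields $D_\mu=((\pa X)^{-1})^\alpha_\mu\pa_\alpha$. We allow a gauge source
\[
H=H_0+H_1\circ X,
\]
where $H_0$ is continuous and piecewise smooth and $H_1$ is smooth. We also allow smooth forcing terms $r_1,r_2$. The existence proof uses only $H_0$; the others are needed in Section \ref{s6}.

For $\bu=(g,U,\varphi)$, the equations \eqref{red2}, \eqref{fluid} and \eqref{RH} lead to the map $\cP(\bu)=(\cE,\cF,\cJ)$, where
\begin{equation}\label{P}
\begin{aligned}
\cE&=g^{\mu\nu}D_\mu D_\nu g-\mathcal R(g,Dg,U,H,DH)-r_1\circ X,\\
\cF&=A^\mu(g,U)D_\mu U-\mathcal B(g,U)Dg-r_2\circ X,\\
\cJ&=[F^\mu(g,U)]D_\mu w .
\end{aligned}
\end{equation}
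We call $\bu$ a \emph{configuration} if $\varphi$ is flat, $g\in C^1$ and $U$ are piecewise smooth, $g$ satisfies \eqref{G}, and the traces on $\{0\}\times S$ form uniformly stable shocks with conormal proportional to $dw$.

\begin{proposition}\label{p:red}
Let $\bu^a=(g^a,U^a,0)$ be a configuration such that $\cP(\bu^a)$ is flat. Then for some $\tau>0$ there is a configuration $\bu$ on $M_\tau$ such that $\bu-\bu^a$ is flat and $\cP(\bu)=0$. Any two such configurations agree for small $t$.
\end{proposition}

\subsection{Proof of Theorem \ref{t1}(1) by Proposition \ref{p:red}}\

\textit{Step 1: An approximate solution.} Take a formal development $(g^f,U^f,\cS)$. Using the flow of a smooth timelike field tangent to $\cS$, choose coordinates in which $\cS=\{w=0\}$ and \eqref{G} holds near $\{0\}\times S$. The conditions \eqref{G} and $U\in\mathcal O\times\R^3$ define convex sets. So a cutoff extends $(g^f,U^f)$ from a smaller collar to $M_T$, for small $T$.

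Take
\[
H_0=\Gamma(g^f),\qquad H_1=0,\qquad r_1=r_2=0 .
\]
Then $W=0$ for $g^f$. By Definition \ref{d:dev} and the Bianchi identity, $\cP(g^f,U^f,0)$ vanishes to infinite order at $\{0\}\times S$.

We now make the error flat on the whole slice. Suppose that $\cE$ and $\cF$ are $O(t^l)$. Adding $t^{l+2}g_l(y)$ to $g$ and $t^{l+1}U_l(y)$ to $U$ changes them by
\[
(l+2)(l+1)\,t^lg^{00}g_l+O(t^{l+1})\qquad\text{and}\qquad (l+1)\,t^lA^0U_l+O(t^{l+1}).
\]
So we can choose $g_l$ and $U_l$ to make both errors $O(t^{l+1})$. By induction, $g_l$ and $U_l$ vanish to infinite order on $S$. Borel summation in $t$ gives a correction which vanishes to infinite order on $S_T$, and therefore affects neither the $C^1$ property of $g$ nor $\cJ$. We obtain a configuration $\bu^a$, with the same Cauchy data, such that $\cP(\bu^a)$ is flat.

\textit{Step 2: The gauge condition.} Let $\bu$ be given by Proposition \ref{p:red}, and return to Cartesian coordinates. We obtain a solution of \eqref{fluid}, \eqref{red} and \eqref{RH}, with front $X(S_\tau)$ and gauge source $H_0\circ X^{-1}$. Since $X-\mathrm{id}$ is flat, this solution induces the given data near $S$ and has the prescribed Taylor series. Moreover $W=0$ at $t=0$.

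By Lemma \ref{l:gauge}(3), $\nabla W=0$ at $t=0$ in the collar where the constraints hold. By Lemma \ref{l:gauge}(2), $W$ is $C^{1,1}$ across the front. It therefore solves $\Box_gW+\Ric\cdot W=0$ across the front as well. This equation has Lipschitz principal coefficients and bounded lower order coefficients, so the local energy inequality gives $W=0$ near $\{0\}\times S$. There \eqref{red} becomes the Einstein equation. Finally, $g$ is $C^{1,1}$ because it is $C^1$ and piecewise smooth. \qed

\section{Proof of Proposition \ref{p:red}}\label{s5}

\subsection{Linearization}
Let $\mathbb E$ be the space of flat triples $(g,U,\varphi)$ with $g\in C^1$, and $\mathbb F$ the space of flat triples $(e,f,j)$. The map $P(\tilde\bu)=\cP(\bu^a+\tilde\bu)$ is built from nonlinear differential operators, traces and extensions. So it is a smooth tame map from a neighborhood of $0$ in $\mathbb E$ to $\mathbb F$.

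Consider a variation $(\delta g,\delta U,\psi)$ of $\bu$, so that $\delta X=(0,\psi\be)$. For any quantity $q$, put
\[
\dot q=\delta q-\psi\,\be^iD_iq .
\]
Since $\delta D_\mu=-D_\mu(\psi\be^i)D_i$, we have $(D_\mu q)^{\displaystyle\cdot}=D_\mu\dot q$. The dot also obeys the chain rule. Moreover, $\dot H=-\psi\,\be^iD_iH_0$, and the dot annihilates $r_1\circ X$ and $r_2\circ X$.

Set $h=\dot g$ and $V=\dot U$. Writing $\delta\cE=\dot\cE+\psi\,\be^iD_i\cE$, and likewise for $\cF$, we get
\begin{align*}
\delta\cE&=g^{\mu\nu}D_\mu D_\nu h+\ell(h,\pa h,V,\psi,\pa\psi),\\
\delta\cF&=A^\mu D_\mu V+\ell(h,\pa h,V,\psi).
\end{align*}
Near $S_T$ we have $\be^iD_iw=1$, and hence $\dot w=-\psi$. Therefore
\[
\delta\cJ=[A^\mu V]D_\mu w-[F^\mu]D_\mu\psi+\ell(h,\psi).
\]
Finally, $Dg$ is continuous. So $\delta g$ is $C^1$ if and only if
\[
[h]=0,\qquad [\pa_wh]=-\psi\,\big[\pa_w(\be^iD_ig)\big].
\]

Thus the equation $DP(\tilde\bu)(\delta g,\delta U,\psi)=\mathbf f$ is equivalent to a system \eqref{lin}, in which $G$ is the pullback of the metric by $X$, and
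\[
\sA^\alpha\pa_\alpha=A^\mu D_\mu,\qquad \mathsf b^a\pa_a\psi=[F^\mu]D_\mu\psi .
\]
For $\bu=\bu^a$ and $t=0$, Majda's condition holds by Lemma \ref{l:Lop}. After decreasing $T$, the hypotheses of Proposition \ref{p:lin} hold uniformly for $\tilde\bu$ in a $C^k$ neighborhood of $0$, with $k\geq4$ fixed.

On this neighborhood $\sM_m\le C_m(1+\|\bu\|_{C^{m+3}})$. So $DP(\tilde\bu)$ is bijective, and its inverse satisfies tame estimates by \eqref{tame}. The inverse is continuous by these estimates and the identity $L_1^{-1}-L_2^{-1}=L_1^{-1}(L_2-L_1)L_2^{-1}$.

\subsection{Existence and smooth dependence}
By Theorem \ref{tNM}, the image of $P$ contains a neighborhood of $\mathbf f_0=P(0)$. We now use a device of Hamilton \cite{H2}. Since $\mathbf f_0$ is flat, its translates $\mathbf f_\tau(t)=\mathbf f_0(t-\tau)$ converge to $\mathbf f_0$ in $\mathbb F$ as $\tau\downarrow0$. So $P(\tilde\bu)=\mathbf f_\tau$ has a solution for small $\tau$. The configuration $\bu=\bu^a+\tilde\bu$ satisfies $\cP(\bu)=0$ on $M_\tau$.

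Suppose that the formal development depends smoothly on a parameter $\vartheta$. The constructions of Section \ref{s4} can then be made smoothly in $\vartheta$. Apply Theorem \ref{tNM} to $(\vartheta,\tilde\bu)\mapsto(\vartheta,P_\vartheta(\tilde\bu))$, and invert at the points $(\vartheta,\mathbf f_\tau)$, where $\mathbf f_\tau$ is the translate for $\vartheta=0$. This proves Theorem \ref{t1}(3).

\subsection{Uniqueness for the reduced system}
Let $\bu$ and $\bu+\mathbf d$ be solutions, with $\mathbf d$ flat. By Taylor's formula, $D\cP(\bu)\mathbf d$ is quadratic in the derivatives of $\mathbf d$ of order at most $2$. Proposition \ref{p:lin} on $M_\tau$ and the product inequality give
\[
\|\mathbf d\|_{C^2(M_\tau)}\le C\|D\cP(\bu)\mathbf d\|_{C^5(M_\tau)}\le C\|\mathbf d\|_{C^2(M_\tau)}\|\mathbf d\|_{C^7(M_\tau)},
\]
with $C$ independent of $\tau$. The last factor tends to zero with $\tau$, so $\mathbf d=0$ for small $t$. This proves Proposition \ref{p:red}. \qed

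\section{Proof of Theorem \ref{t1}: uniqueness}\label{s6}

Let $(g,U,\cS)$ and $(g',U',\cS')$ be developments of the same data. As in Section \ref{s4}, we choose coordinates in which both fronts are $\{w=0\}$ and \eqref{G} holds. We work near $\{0\}\times S$, and $C\ge1$ denotes a large constant which exceeds the coordinate speed of light.

\textit{Step 1: The Taylor series agree.} Extend each of $(g_\pm,U_\pm)$ and $(g'_\pm,U'_\pm)$ smoothly across the front. Let $\Psi_\pm$ be the smooth map which sends each unit speed $g_\pm$-geodesic normal to $\{t=0\}$ to the normal $g'_\pm$-geodesic from the same point. By the classical uniqueness theorem,
\begin{equation}\label{outside}
\Psi_\pm^*(g'_\pm,U'_\pm)=(g_\pm,U_\pm)\qquad\text{for }\pm w\ge Ct .
\end{equation}
By continuity, this identity holds to infinite order at $\{0\}\times S$. So on the front the transformation rule for Christoffel symbols gives
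\begin{equation}\label{chris}
\pa_\alpha\pa_\beta\Psi_\pm^\mu=\Gamma^\sigma_{\alpha\beta}(g_\pm)\,\pa_\sigma\Psi^\mu_\pm-\big(\Gamma^\mu_{\sigma\rho}(g'_\pm)\circ\Psi_\pm\big)\pa_\alpha\Psi^\sigma_\pm\,\pa_\beta\Psi^\rho_\pm+O(t^\infty).
\end{equation}

On the front define
\[
d=w\circ\Psi_+,\qquad J=(\Psi_+-\Psi_-,\ \pa\Psi_+-\pa\Psi_-).
\]
Both vanish at $t=0$. Since $g$ and $g'$ are $C^1$, the Christoffel symbols of the two sides of either metric differ by $O(w)$. Hence \eqref{chris} gives
\[
|\pa_tJ|\lesssim|J|+|d|+O(t^\infty).
\]

By \eqref{RH} for the second development, $(F'^\mu_+-F'^\mu_-)\pa_\mu w=O(w)$. Evaluate this at $\Psi_+$ and pull it back. Replacing $\Psi_+$ by $\Psi_-$ in the term $F'_-$ costs $O(|J|)$, so
\[
[F^\mu]\pa_\mu(w\circ\Psi_+)=O(|J|+|d|)+O(t^\infty).
\]
By \eqref{RH} for the first development, the left side equals $[F^a]\pa_ad$. The vectors $[F^a]$ are independent by Lemma \ref{l:Lop}. Hence $|\pa_td|\lesssim|J|+|d|+O(t^\infty)$.

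Gronwall's inequality shows that $J$ and $d$ are flat. By \eqref{chris}, so is $\pa^2\Psi_+-\pa^2\Psi_-$ on the front. We may therefore add to $\Psi_\pm$ terms
\[
\chi_1(w/t)\,(q_0+q_1w+q_2w^2),
\]
with $q_i(t,z)$ flat and $\chi_1$ a cutoff supported in $[-1,1]$ and equal to $1$ near $0$, so that the two maps join to a $C^2$ diffeomorphism which preserves the front. Pull $(g',U')$ back by it. In view of \eqref{outside}, we may now assume that
\begin{equation}\label{wedge}
(g'-g,\ U'-U)\ \text{is flat and supported in the wedge }\{|w|\le Ct\}.
\end{equation}
Extend $(g,U)$ to $t<0$, piecewise smoothly and with $g\in C^1$, and let $(g',U')=(g,U)$ there. This extension need not solve any equation.

\textit{Step 2: A common gauge.} The front is noncharacteristic for $\Box_g$. On each side, solve $\Box_g\Theta^\mu=0$ as a formal power series in $w$, with $\Theta^\mu=x^\mu+O(w^2)$, and sum the series by Borel's lemma. The coefficient of $w^2$ is the same on both sides because $g\in C^1$. So $\Theta$ is a piecewise smooth $C^2$ diffeomorphism near $\{0\}\times S$. The function
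\[
H_1=-(\Box_g\Theta)\circ\Theta^{-1}
\]
vanishes to infinite order on the front from both sides, and is therefore smooth.

Next we solve $\Box_{g'}\Theta'=-H_1\circ\Theta'$ with $\Theta'=\Theta+\theta$ and $\theta$ flat. The equation reads
\[
\Box_{g'}\theta+H_1(\Theta+\theta)-H_1(\Theta)=(\Box_g-\Box_{g'})\Theta,\qquad [\theta]=[\pa_w\theta]=0 .
\]
Its right side is flat and supported in the wedge. Extend the coefficients to $M_T$ by a cutoff. Theorem \ref{tNM} and the last statement of Proposition \ref{p:lin} give a piecewise smooth solution for a short time, exactly as in Section \ref{s5}. By finite speed of propagation, $\theta$ is supported in the wedge. The equation shows that $[\pa_w^2\Theta']=0$, so $\Theta'$ is $C^2$.

\textit{Step 3: Conclusion.} Push the first development forward by $\Theta$ and the second by $\Theta'$, and call the new coordinates $(t,x)$ again. Both metrics are $C^1$ and satisfy $\Gamma=H_1$. The first front is $\{w=0\}$, and the second is $\{w=\varphi'\}$ with $\varphi'$ flat.

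Since $\Theta=x+O(w^2)$, the two solutions coincide outside $\{|w|\le2Ct\}$, and both solve \eqref{EE} and \eqref{RH} in $\{|w|\le3Ct\}$. Extend them in the same way to $M_T$, for small $T$, and extend $H_1$ smoothly.

Let $r_1,r_2$ be the errors of the first solution in \eqref{red2} and \eqref{fluid}, with gauge source $H_1$. They vanish in the larger wedge, so they are smooth on $M_T$. They are also the errors of the second solution. After flattening the second front, we thus have two configurations which solve $\cP=0$, with $H_0=0$ and the same $H_1,r_1,r_2$. Their difference is flat, by \eqref{wedge} and the properties of $\theta$.

By Proposition \ref{p:red} they agree for small $t$. Hence $(\Theta')^{-1}\circ\Theta$, composed with the diffeomorphism of Step 1, is the required isometry. \qed

\section{Proof of Theorem \ref{t2}}\label{s7}

\subsection{Solving the constraints for the fluid}
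Let $\Xi(U)$ denote the right side of \eqref{con}, together with the particle density $\mathfrak n=-n\,g(u,\mathbf N)$. These are the components of $F^\mu\mathbf N_\mu$. Since $A^\mu\mathbf N_\mu$ is invertible, $\Xi$ is a local diffeomorphism, depending smoothly on $\bar g$. Near a given state we can therefore use the familiar device of reading
\begin{equation}\label{alg}
\Xi(U)=\big(\Phi(\bar g,K),\mathfrak n\big)
\end{equation}
as the definition of $U$.

Let $\mathsf a$ and $\mathsf k$ be symmetric tensors along $S$, extended independently of $w$. Suppose that we add $\alpha(w)\mathsf a$ to $\bar g$ and $\beta(w)\mathsf k$ to $K$. If $\alpha,\alpha',\beta$ and $w$ are $O(\varepsilon)$, and $\alpha'',\beta'$ are bounded, then $\Phi$ changes by
\begin{equation}\label{symb}
\big(\alpha''\sigma_1(\mathsf a),\ \beta'\sigma_2(\mathsf k)\big)+O(\varepsilon).
\end{equation}
Here, with all operations taken with respect to $\bar g$ on $S$,
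\[
\sigma_1(\mathsf a)=\tfrac12\big(\mathsf a(\nabla w,\nabla w)-|dw|^2\tr\mathsf a\big),\qquad \sigma_2(\mathsf k)=\mathsf k(\nabla w,\cdot)-(\tr\mathsf k)\,dw .
\]

\begin{proof}[Proof of Theorem \ref{t2}(1)]
Take smooth $\bar g,K$ with the prescribed values, and add $w^2\mathsf a_\pm$ and $w\mathsf k_\pm$ on the two sides. The maps $\sigma_1$ and $\sigma_2$ are onto. So we can choose $\mathsf a_\pm,\mathsf k_\pm$ such that \eqref{con} holds on $S$ for the prescribed states. Extend $\mathfrak n_\pm$ smoothly, and define $U_0$ near $S$ by \eqref{alg}.
\end{proof}

\subsection{Construction of compatible data}
\begin{proof}[Proof of Theorem \ref{t2}(2)]
\textit{Step 1: A formal shock.} Extend $\bar g_-$, $K_-$ and $\mathfrak n_-$ smoothly across $S$, and use \eqref{alg}. This extends the data on the side $-$ to smooth data near $S$ which satisfy the constraints. Let $(g_-,U_-)$ be a smooth solution of \eqref{EE} with these data, and set $H=\Gamma(g_-)$.

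Choose any smooth hypersurface $\cS$ through $S$ whose conormal along $S$ is $\nu$. Since $A^\mu\nu_\mu$ is invertible, \eqref{RH} determines a smooth state $U_+$ on $\cS$ near $S$, equal to $U_{0+}$ on $S$. The hypersurface $\cS$ is noncharacteristic for \eqref{fluid} and \eqref{red2}. So, by a formal power series and Borel's lemma, there are smooth $(g_+,U_+)$ which solve these equations to infinite order on $\cS$, with this value of $U_+$ and with $(g_+,\pa g_+)=(g_-,\pa g_-)$ on $\cS$.

By Lemma \ref{l:gauge}(2), $W_+$ and $\nabla W_+$ vanish on $\cS$. The equation in Lemma \ref{l:gauge}(1) holds to infinite order there, so $W_+$ vanishes to infinite order on $\cS$. Hence $(g_+,U_+)$ solves \eqref{EE} to infinite order on $\cS$.

\textit{Step 2: Gluing.} Let $(\bar g_*,K_*,U_*)$ be the data induced by $(g_+,U_+)$ on $\{t=0,\ w\ge0\}$, and let $\mathfrak n_*$ be their particle density. Since $\bar g\in C^1$ and $K\in C^0$,
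\[
\bar g_*-\bar g=w^2\mathsf a+O(w^3),\qquad K_*-K=w\mathsf k+O(w^2),\qquad U_*-U_0=O(w).
\]
Both sets of data satisfy \eqref{con} on $S$, with the same right side. By \eqref{symb},
\begin{equation}\label{null}
\sigma_1(\mathsf a)=0,\qquad \sigma_2(\mathsf k)=0 .
\end{equation}

Let $\chi_\varepsilon=\chi_2(w/\varepsilon)$, where $\chi_2$ is a cutoff with small support which equals $1$ near $0$. Leave the side $-$ unchanged, and on the side $+$ set
\[
(\bar g_\varepsilon,K_\varepsilon,\mathfrak n_\varepsilon)=(1-\chi_\varepsilon)(\bar g,K,\mathfrak n)+\chi_\varepsilon(\bar g_*,K_*,\mathfrak n_*).
\]
The change is $O(\varepsilon)$ in $C^1\times C^0\times L^\infty$. The terms $O(w^3)$ and $O(w^2)$ above contribute $O(\varepsilon)$ to $\Phi$. By \eqref{symb} and \eqref{null}, so do the leading terms. Thus
\[
\Phi(\bar g_\varepsilon,K_\varepsilon)=\Phi(\bar g,K)+O(\varepsilon).
\]
For small $\varepsilon$, \eqref{alg} therefore defines $U_\varepsilon=U_0+O(\varepsilon)$, and the constraints hold exactly.

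Where $\chi_\varepsilon=1$, the state $U_*$ solves \eqref{alg} to infinite order at $S$. So $U_\varepsilon-U_*$ vanishes to infinite order on $S$. Extend this difference by zero across $S$ and independently of $t$, and add it to $U_+$. We obtain a formal development of $(\bar g_\varepsilon,K_\varepsilon,U_\varepsilon)$, which completes the proof.
\end{proof}

\section{Appendix}

\subsection{Proof of Lemma \ref{l:Lop}}
This is the classical normal mode computation \cite{Ko,AR}, arranged so that it applies to any spacelike foliation. We use Minkowski coordinates $(x^0,x^1,x')$ adapted to the frame \eqref{frame}, so that the front is $x^1=0$. Write $\zeta=(s,\zeta')$. Since $dt$ is timelike, $\zeta$ lies in the convex tube
\[
\mathcal Z=\{\re s>|\re\zeta'|\}.
\]
Recall that, for $0\le\sigma\le1$, the hyperbolic polynomial $s^2-\sigma^2\zeta'\cdot\zeta'$ has no zero in $\mathcal Z$. In the same way, \eqref{char} does not vanish when $\re\xi$ is timelike.

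\textit{Step 1: The decaying modes.} Consider the roots $k$ of \eqref{char} at $\xi=\zeta+k\,dx^1$. The real numbers $\mu$ for which $\re\zeta+\mu\,dx^1$ is timelike form an interval. This interval contains $0$, and also the value for which this covector equals $\gamma\,dt$. It contains the real part of no root. Hence a mode decays along the slices of $t$ exactly when it decays in $x^1$ for fixed $(x^0,x')$, and the number of such modes is constant on $\mathcal Z$.

At $\zeta=(1,0)$ the roots are the negative reciprocals of the characteristic speeds. By \eqref{Lax}, there are no decaying modes on the side $-$ and four on the side $+$.

\textit{Step 2: A relation on $E(\zeta)$.} We drop the subscript $+$ and write $\lambda=\cosh a$. Let $\mathsf p=\delta p/(\varrho+p)$, $\mathsf q=\delta a$, and let $\mathsf u$ be the variation of the $x'$ components of $u$. The linearized Euler equations contain
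\begin{equation}\label{ac}
\begin{aligned}
c^{-2}(\pa_0+v\pa_1)\mathsf p+(\pa_1+v\pa_0)\mathsf q+\lambda^{-1}\nabla'\cdot\mathsf u&=0,\\
(\pa_0+v\pa_1)\mathsf q+(\pa_1+v\pa_0)\mathsf p&=0,\\
(\pa_0+v\pa_1)\mathsf u+\lambda^{-1}\nabla'\mathsf p&=0 .
\end{aligned}
\end{equation}
So $\mathsf p$ solves a second order equation with symbol $c^{-2}(s+vk)^2-(k+vs)^2-\lambda^{-2}\zeta'\cdot\zeta'$. Its two roots are given by
\begin{equation}\label{roots}
\lambda^2\big((1-v^2c^{-2})k-v(c^{-2}-1)s\big)=\pm c^{-1}\omega,\qquad \omega^2=s^2-\kappa^2\zeta'\cdot\zeta',
\end{equation}
where $\kappa^2=\lambda^2(c^2-v^2)\in(0,1)$, and $\omega$ is the holomorphic square root on $\mathcal Z$ with $\omega(1,0)=1$. Checking at $\zeta=(1,0)$, we see that the decaying root is the one with the minus sign.

Subtract $v$ times the first equation of \eqref{ac} from the second. This eliminates $\pa_1\mathsf q$. By \eqref{roots}, the traces of the decaying solutions satisfy
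\begin{equation}\label{L}
\mathsf L_\zeta(V):=s\,\mathsf q-c^{-1}\omega\,\mathsf p-\lambda v\,\zeta'\cdot\mathsf u=0 .
\end{equation}

\textit{Step 3: The jump conditions.} Keep the state $-$ fixed and move the front to $x^1=\psi(x^0,x')$. To first order, its normal is boosted by the rapidity $\pa_0\psi$ and rotated by $\nabla'\psi$.

In the boosted frame the incoming rapidity is $a_--\pa_0\psi$. The rotation does not change $\nu(u_-)$ to first order, and the projections of $u_\pm$ to the front must stay parallel. Write $a'=da_+/da_-$ and $p'=dp_+/da_-$. Then the solution $V^\psi$ of $A^1V=\psi[F^a]\zeta_a$ has the components
\[
\mathsf q=(1-a')s\psi,\qquad \mathsf p=-\frac{p'}{\varrho+p}\,s\psi,\qquad \mathsf u=\lambda(v_--v)\zeta'\psi .
\]
Hence $\mathsf L_\zeta(V^\psi)=\Delta\psi$, where
\[
\Delta=(1-a'-B)s^2+\frac{p'}{c(\varrho+p)}\,s\omega+B\omega^2,\qquad B=\frac{v(v_--v)}{c^2-v^2}.
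\]
The conditions \eqref{stab} say exactly that the three coefficients of $\Delta$ are positive.

\textit{Step 4: The lower bound.} If $s=i\mu\omega$ with $\mu$ real, then $(1+\mu^2)s^2=\mu^2\kappa^2\zeta'\cdot\zeta'$, which is impossible in $\mathcal Z$. By connectedness, $\re(s/\omega)>0$ on $\mathcal Z$. A quadratic polynomial with positive coefficients has no zero in the closed right half plane. Therefore $|\Delta|\gtrsim|s|^2+|\omega|^2$.

For $\zeta=\gamma\,dt+i\xi$ with $\gamma\ge0$, the equations $s=0$ and $\omega^2=0$ force $\zeta=0$. By homogeneity, $|\Delta|\gtrsim|\zeta|^2$.

Now let $(V,0)\in E(\zeta)$ and $j=A^1V-\psi[F^a]\zeta_a$. Then $V=V^\psi+(A^1)^{-1}j$, and \eqref{L} gives $|\Delta||\psi|\lesssim|\zeta||j|$. So $|\zeta||\psi|+|V|\lesssim|j|$, which is \eqref{Lop}. Taking $V=0$ and $\gamma\to0$ in \eqref{Lop} shows that the vectors $[F^a]$ are independent. \qed

\subsection{Guide to the notation}\

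\medskip
\begin{center}
\begin{tabular}{ll}
$S$, $\cS$, $S_T$ & the initial shock, the front, the flattened front\\
$w$, $z$ & signed distance to $S$, nearest point of $S$\\
$F^\mu$, $A^\mu$ & fluxes of the fluid and their Jacobians\\
$H$, $W$ & gauge source and gauge defect, see \eqref{red}\\
$X$, $D_\mu$, $\cP$ & flattening map, Cartesian derivatives, reduced system \eqref{P}\\
$h$, $V$, $\psi$ & good unknowns for the metric, the fluid and the front\\
$\mathbf P$, $\he$, $\hw$ & elliptic operator and decomposition of Lemma \ref{l:wave}
\end{tabular}
\end{center}

\end{document}
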